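\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks[2]

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\ld}{\lambda}
\newcommand{\Ld}{\Lambda}
\newcommand{\kk}{\kappa}
\newcommand{\dd}{\partial}
\newcommand{\cj}{\overline}
\newcommand{\les}{\lesssim}
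\newcommand{\lea}{\lessapprox}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\W}[1]{[\![#1]\!]}
\newcommand{\Sm}{\mathop{{\sum}^{*}}}
\newcommand{\dk}{\,d\mathbf{k}}
\newcommand{\Ein}{E_{\rm in}}
\newcommand{\Eout}{E_{\rm out}}
\newcommand{\Edir}{E_{\rm dir}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[Relaxation of the Gibbs dynamics for the 2-$d$ NLS]
{Relaxation and the linearized wave kinetic equation for the Gibbs dynamics of the 2-$d$ defocusing nonlinear Schr\"odinger equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the defocusing Wick ordered nonlinear Schr\"odinger equations of any odd degree on a large two-dimensional torus, with small coupling constant $\ld$ and with data distributed according to the Gibbs measure. There is no lattice, ultraviolet cutoff or noise. We prove that the time correlations of the Fourier modes decay exponentially on the time scale $\ld^{-2}$, and that the fluctuations of the energy spectrum follow the wave kinetic equation linearized at the Rayleigh--Jeans distribution. Both results hold over a diverging number of kinetic times. As a consequence, the time average of the energy of each mode approaches its thermal average. The only information on the solution used in the proof is its law at each fixed time.
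\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Nonlinear Schr\"odinger equations}
Let $m\ge2$ be an integer and let $\T_L^2=(\R/L\Z)^2$. We study the defocusing Wick ordered nonlinear Schr\"odinger equation (NLS)
\begin{equation}\label{NLS}
i\dd_tu=(1-\Delta)u+\ld:\!|u|^{2m-2}u\!:\,,\qquad (t,x)\in\R\times\T_L^2,
\end{equation}
where the coupling constant $\ld>0$ is small and $L$ is large. The term $u$ on the right-hand side can be removed by a phase rotation.

It is known that \eqref{NLS} has global dynamics preserving the Gibbs measure. Invariance alone, however, does not say that these dynamics resemble thermal motion. The linear flow also preserves its Gibbs measure, and yet it keeps the energy of each mode constant forever. Our goal is to show that the nonlinear dynamics relax, and to compute how they do so.

\subsection{Gibbs measures}
Let $\Z_L^2=\frac{2\pi}{L}\Z^2$, $\jb k=(1+|k|^2)^{1/2}$ and $n(k)=\jb k^{-2}$. We write
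\[
u(x)=\frac1L\sum_{k\in\Z_L^2}\frac{a_k}{\jb k}e^{ik\cdot x}.
\]
The Gaussian free field $\mu$ is the law of $u$ when the $a_k$ are independent standard complex Gaussian variables. Let $u_M$ be the projection of $u$ onto $\{|k|\le M\}$. Denoting the Wick ordering with respect to $\mu$ by colons, the limits
\[
V=\lim_{M\to\infty}V_M=\lim_{M\to\infty}\frac1m\int_{\T_L^2}:\!|u_M|^{2m}\!:dx,
\qquad
:\!|u|^{2m-2}u\!:\ =\lim_{M\to\infty}:\!|u_M|^{2m-2}u_M\!:
\]
exist in $L^p(\mu)$ and in $L^p(\mu;H^{-1})$ for all $p<\infty$, and the Gibbs measure $d\rho=Z^{-1}e^{-\ld V}d\mu$ is well defined. See Oh and Thomann \cite[Propositions 1.1--1.3]{OT}.

\begin{definition}
A \emph{Gibbs solution} is a random element $u$ of $C(\R;H^{-1}(\T_L^2))$ which almost surely solves \eqref{NLS} in the sense of distributions, and such that $u(t)$ has law $\rho$ for every $t\in\R$.
\end{definition}

Gibbs solutions were constructed by Bourgain \cite{BO96} for $m=2$, and by Oh and Thomann \cite[Theorem 1.4]{OT} for all $m$ through a compactness argument. Deng, Nahmod and Yue \cite{DNY} then proved, for all $m$, that the truncated dynamics converge almost surely. The values of $\ld$ and $L$ play no role in these constructions. Our results apply to every Gibbs solution.

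\subsection{The wave kinetic equation}
Given $k_0=k\in\R^2$, we integrate over $k_1,\dots,k_{2m-1}\in\R^2$ subject to $\sum_{j=0}^{2m-1}(-1)^jk_j=0$, and we set
\[
d\mathbf k=\prod_{j=1}^{2m-2}\frac{dk_j}{(2\pi)^2},\qquad \Omega=\sum_{j=0}^{2m-1}(-1)^j|k_j|^2,\qquad c_m=m!\,(m-1)!.
\]
Wave turbulence theory predicts that, in the kinetic time $\tau=\ld^2t$, the spectrum of a solution obeys the $2m$-wave kinetic equation
\[
\dd_\tau f(k)=2\pi c_m\int\delta(\Omega)\Big(\sum_{j=0}^{2m-1}\frac{(-1)^j}{f(k_j)}\Big)\prod_{j=0}^{2m-1}f(k_j)\dk .
\]
The Rayleigh--Jeans distribution $f=n$ is stationary. Writing $f=n(1+\varphi)$ and linearizing gives $\dd_\tau\varphi=\cL\varphi$, where
\begin{equation}\label{lin}
\cL\varphi(k)=-2\pi c_m\int\delta(\Omega)\,\Phi(\varphi)\prod_{j\ge1}n(k_j)\dk,
\qquad \Phi(\varphi)=\sum_{j=0}^{2m-1}(-1)^j\jb{k_j}^2\varphi(k_j).
\end{equation}
We also define
\begin{equation}\label{Theta}
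S_k(\tau)=\int e^{i\tau\Omega}\prod_{j\ge1}n(k_j)\dk,\qquad
\Theta(k)=c_m\Big(\jb k^2\int_0^\infty S_k(\tau)d\tau-iS_k(0)\Big).
\end{equation}
The real part of $\Theta$ is the damping rate
\begin{equation}\label{Gamma}
\Gamma(k)=\pi c_m\jb k^2\int\delta(\Omega)\prod_{j\ge1}n(k_j)\dk>0 .
\end{equation}
Although $n\notin L^1(\R^2)$, these objects need no further renormalization.

\begin{proposition}\label{PROP:coef}
We have $|S_k(\tau)|\les\jb\tau^{-2}$, and the function $\Gamma$ is bounded. The operator $\cL$ is bounded, self-adjoint and non-positive on $L^2(\R^2)$.
\end{proposition}

\subsection{Relaxation for the Wick ordered NLS}
Let $\ell=\log(1/\ld)$. We fix $\delta>0$ and assume that
\begin{equation}\label{range}
\ld^{-2-\delta}\le L\le e^{\ell^{3/2}} .
\end{equation}
The lower bound says that the torus is larger than the mean free path. Every scaling law $\ld=L^{-\gamma}$ with $0<\gamma<\frac12$ is included.

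A \emph{mode} is a pair $\kk=(\iota,k)$ with $\iota\in\{\pm1\}$ and $k\in\Z_L^2$. It has frequency $|k|$, charge $\iota$, momentum $\iota k$ and energy $e_\kk=\iota\jb k^2$. We set $a_\kk=a_k$ and $\Theta(\kk)=\Theta(k)$ if $\iota=1$, and we take their complex conjugates if $\iota=-1$. For a list of modes $\boldsymbol\kk=(\kk_1,\dots,\kk_d)$, let $H_{\boldsymbol\kk}=\ :\!a_{\kk_1}\cdots a_{\kk_d}\!:$.

\begin{theorem}\label{THM:1}
Let $m\ge2$. There exists $c_0=c_0(m)>0$ with the following property. Given $\delta>0$ and $d_0\ge1$, let $\ld$ be sufficiently small, let $L$ satisfy \eqref{range}, and let $u$ be a Gibbs solution. Then, for all
\begin{equation}\label{times}
0\le t\le c_0\,\ld^{-2}\log\log(1/\ld)
\end{equation}
and all lists $\boldsymbol\kk,\boldsymbol\kk'$ of at most $d_0$ modes with frequencies at most $\ell$, we have
\[
\bigg|\E\Big[H_{\boldsymbol\kk}(u(t))\cj{H_{\boldsymbol\kk'}(u(0))}\Big]
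-\prod_{j}e^{-ite_{\kk_j}-\ld^2t\,\Theta(\kk_j)}\int H_{\boldsymbol\kk}\cj{H_{\boldsymbol\kk'}}\,d\mu\bigg|\le e^{-\ell^{1/30}} .
\]
\end{theorem}

In particular,
\begin{equation}\label{twopt}
\E\big[a_k(t)\cj{a_k(0)}\big]=e^{-it\jb k^2-\ld^2t\,\Theta(k)}+o(1).
\end{equation}
More generally, the two-time moments of finitely many modes are asymptotically those of independent Ornstein--Uhlenbeck processes.

The second theorem concerns the fluctuations of the spectrum. For $\varphi\in C_c^\infty(\R^2)$, let
\[
\zeta_\varphi(t)=\frac1L\sum_{k\in\Z_L^2}\varphi(k)\Big(|a_k(t)|^2-\int|a_k|^2d\rho\Big).
\]

\begin{theorem}\label{THM:2}
Let $m\ge2$, $\delta>0$ and $\varphi,\varphi'\in C_c^\infty(\R^2)$. Let $\ld$ be sufficiently small, let $L$ satisfy \eqref{range}, and let $u$ be a Gibbs solution. Then, for all $t$ as in \eqref{times},
\[
\bigg|\E\Big[\zeta_\varphi(t)\cj{\zeta_{\varphi'}(0)}\Big]-\int_{\R^2}\big(e^{\ld^2t\cL}\varphi\big)\cj{\varphi'}\,\frac{dk}{(2\pi)^2}\bigg|\le e^{-\ell^{1/30}} .
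\]
\end{theorem}

Since $\ld^2t$ is allowed to diverge, we obtain the following form of the ergodic hypothesis.

\begin{corollary}\label{COR:erg}
Let $Q$ be a polynomial. For $\ld$, $L$ and $u$ as in Theorem~\ref{THM:1} with $d_0=2\deg Q$, for $|k|\le\ell$, and for $t>0$ as in \eqref{times}, we have
\[
\E\bigg|\frac1t\int_0^tQ\big(|a_k(t')|^2\big)dt'-\int_0^\infty Q(y)e^{-y}dy\bigg|^2\le C_Q\Big(\frac1{\Gamma(k)\ld^2t}+e^{-\ell^{1/30}}\Big).
\]
\end{corollary}

The closest earlier result is due to Lukkarinen and Spohn \cite{LS}. They proved the analogue of \eqref{twopt} for the cubic NLS on the lattice $\Z^d$, $d\ge4$, when $\ld^2t$ is below a small constant. They observed that the restriction on time appears artificial. They also singled out the local equation in the continuum, whose Gibbs measure is singular at short distances, as a harder problem. See \cite{Faou} for a linearized result on three-wave systems and \cite{MNST} for lattice fermions.

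Out of equilibrium, following \cite{BGHS,CG}, Deng and Hani derived the kinetic equation from the cubic NLS in dimensions $d\ge3$, first for short kinetic times \cite{DH1} and then on the whole lifespan of its solution \cite{DH2}. Their data are Gaussian with a Schwartz spectrum. This excludes the Gibbs measure, which is not Gaussian and has infinite mass per unit area. For the quintic equation, see \cite{dS}. For hard spheres, the analogue of Theorem~\ref{THM:2} was proved by Bodineau, Gallagher, Saint-Raymond and Simonella \cite{BGSS}. We know of no earlier relaxation result for the Gibbs dynamics of \eqref{NLS}, for any $m$.

The proof is carried out on observables. We expand them in Wick polynomials adapted to the Gibbs measure, as in Lukkarinen and Marcozzi \cite{LM}. The Liouville operator then becomes an operator on a Fock space, which splits and merges waves. There are two main steps.

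The first step is an a priori bound (Proposition~\ref{PROP:holder}). In the interaction picture, polynomial observables of a Gibbs solution vary no faster than $\ld$ times a Brownian motion, up to logarithms. The bound in a given degree requires the same bound in a higher degree. We close this hierarchy by squaring the length of the kinetic time interval at each stage. No diagrams of high order in the dynamics are needed, and all frequencies are treated at once.

The second step is the construction of an approximate solution in which waves only split and are damped. By dispersion, the waves so created stay apart (Lemma~\ref{LEM:prox}). Hence they merge, to leading order, only immediately after a splitting. This produces $\Theta$ and $\cL$. The weight of the $j$th generation decays exponentially in $j$ at every kinetic time, and this gives the long time range.

The idea of controlling a remainder by invariance is taken from \cite{LS,BGSS} and goes back to the use of unitarity by Erd\H os and Yau \cite{EY}. We also use smoothing estimates in the spirit of Kato \cite{Kato} and Klainerman and Machedon \cite{KM}, and the dyadic construction of the Young integral (see \cite{Gub}).

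\begin{remark}
Replacing $u$ by $\beta^{-1/2}u$ turns the problem with coupling $1$ at inverse temperature $\beta$ into \eqref{NLS} with $\ld=\beta^{1-m}$. The theorems thus describe the Gibbs dynamics at low temperature.
\end{remark}

\begin{remark}
Our results are asymptotic as $\ld\to0$. We do not prove ergodicity or mixing at a fixed value of $\ld$, and we do not treat tori smaller than the mean free path.
\end{remark}

Section~\ref{SEC:2} contains the static estimates. In Section~\ref{SEC:3} we compute the Liouville operator and bound its time averages, and in Section~\ref{SEC:4} we deduce the a priori bound. The approximate solution is studied in Section~\ref{SEC:5}, and the main results are proved in Section~\ref{SEC:6}. Appendix~\ref{SEC:A} deals with the kinetic coefficients and proves Proposition~\ref{PROP:coef}.

\section{On the Gibbs measure on a large torus}\label{SEC:2}

From now on, $\ld$ is sufficiently small and \eqref{range} holds. We fix
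\[
T=\ld^{-2}\log\ell,\qquad N=e^{\ell^2},\qquad \Ld=e^{\ell^{1/2}},\qquad J=\lfloor\ell^{1/10}\rfloor .
\]
Constants may depend on $m,\delta,d_0,\varphi,\varphi'$. We write $X\lea Y$ if $X\le e^{C\ell^{3/5}}Y$. This absorbs $\Ld^{CJ}$, and also $\ell^{Cd}$ for $d\le\ell^{1/5}$, but no power of $\ld$.

The symbol $\Sm$ denotes a sum over $\Z_L^2$ with a factor $L^{-2}$ for each free momentum. Frequencies are at most $N$ unless stated otherwise. We set $\sigma_N=\Sm n(k)\les\ell^2$. For $b\le2m$, even without the restriction on the frequencies, a dyadic decomposition gives
\begin{equation}\label{conv}
\Sm_{k_1+\dots+k_b=p}\ \prod_in(k_i)\les\frac{\log^C(2+M)}{\jb M^2}
\end{equation}
with $M=|p|$. The same bound holds with any $M\ge|p|$ if the sum is restricted to $\max_i|k_i|\ge M$.

\subsection{Cumulants}
Let $\cj\kk=(-\iota,k)$, and let $\dd_\kk$ be the derivative in the variable indexed by $\kk$. Set
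\[
P(a)=\frac1m\int_{\T_L^2}|u_N|^{2m}dx,\qquad\text{so that}\qquad V_N=e^{-\frac12\sum_\kk\dd_\kk\dd_{\cj\kk}}P .
\]
The truncated Gibbs measure is $d\nu=Z_N^{-1}e^{-\ld V_N}d\mu$. Its cumulant generating function is
\[
K(\xi)=\log\int e^{\xi\cdot a}d\nu=\frac12\sum_\kk\xi_\kk\xi_{\cj\kk}+K_1(\xi),\qquad \xi\cdot a=\sum_\kk\xi_\kk a_\kk .
\]

\begin{lemma}\label{LEM:cum}
Let $1\le j\le\ell^{1/2}$. The derivative $\dd_{\kk_1}\cdots\dd_{\kk_j}K_1(0)$ vanishes unless the total charge and the total momentum are zero, and
\[
|\dd_{\kk_1}\cdots\dd_{\kk_j}K_1(0)|\le\ld\ell^CL^{2-j}\prod_{i=1}^j\jb{k_i}^{-1}.
\]
If $j\neq2m$, the factor $\ld$ can be replaced by $\ld^2$.
\end{lemma}

\begin{proof}
The first claim follows from gauge and translation invariance. For the bound, we expand in the coupling constant by integration by parts, as in \cite{GJ}. We keep $\ell,N,L$ fixed and denote the coupling constant by $\ld'\in[0,\ld]$.

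As a function of $u_N(x)\in\R^2$, the polynomial $:\!|u_N(x)|^{2m}\!:$ has Hessian bounded below by $-C\sigma_N^{m-1}$. Since $\ld\sigma_N^{m-1}\ll1$, the law of $u_N$ under $\nu$ has an even log-concave density with respect to the Gaussian measure with twice the free covariance. The Brascamp--Lieb inequality \cite[Theorem 5.1]{BL} states that, in this situation, the $p$th absolute moment of a real linear functional is at most its Gaussian value, for all $p\ge1$. Hence $\|u_N(x)\|_{L^p(\nu)}\les(p\sigma_N)^{1/2}$.

Let $w_i$ denote $u_N(x_i)$ or its conjugate. It follows that the $\nu$-expectation of $:\!w_1\cdots w_d\!:$ is at most $(Cd\sigma_N)^{d/2}$. We write polynomials as integrals of such Wick products against finite measures, and we call the total variation of these measures the \emph{weight}. A product of $j$ modes has weight at most $(\ell^CNL)^j$.

The covariance kernel $G_N$ of $u_N$ under $\mu$ satisfies $|G_N|\le\sigma_N$. Comparing it in $L^2$ with the Green function of $1-\Delta$, we also get $\|G_N\|_{L^1}\le1+CL/N\le2$. If $w_1=u_N(x_1)$, Gaussian integration by parts gives
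\[
\int:\!w_1\cdots w_d\!:d\nu=-\ld'\int_{\T^2_L}G_N(x_1-y)\int:\!w_2\cdots w_d\!:\ :\!|u_N|^{2m-2}u_N(y)\!:d\nu\,dy,
\]
and similarly for the conjugate. We expand the right-hand side in Wick products. The degree increases by at most $2m-2$. As long as $d\les\ell^2$, the weight is multiplied by at most $\ld'\ell^C$.

We repeat this $M=\lfloor\ell^2\rfloor$ times on all non-constant terms. A moment of order $j$ is then a polynomial in $\ld'$ of degree less than $M$, with $i$th coefficient at most $\ell^{Ci}(\ell^CNL)^j$, plus a remainder of size at most $(\ld'\ell^C)^M(\ell^CNL)^j$. Cumulants are polynomials in the moments, so they have an expansion of the same form. Its polynomial part is necessarily the Taylor polynomial at $\ld'=0$. At $\ld'=\ld$, the remainder is at most $e^{-\ell^3/2}\le\ld^2(NL)^{-j}$.

The Taylor coefficient of order $i\ge1$ is $(-1)^i/i!$ times the joint cumulant, under $\mu$, of $a_{\kk_1},\dots,a_{\kk_j}$ and $i$ copies of $V_N$. This is a sum over at most $(Ci)^{2mi}$ connected graphs with $i$ vertices of degree $2m$, $j$ external lines and no self-contractions. Such a graph has $b=mi-\frac j2-i+1$ independent loops. Using $n\le1$ on a spanning tree, we bound its value by
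\[
C^iL^{(2-2m)i}(L^2\sigma_N)^b\prod\jb{k_l}^{-1}=C^i\sigma_N^bL^{2-j}\prod\jb{k_l}^{-1}.
\]
The term of order $i<M$ is therefore at most $(\ld\ell^C)^iL^{2-j}\prod\jb{k_l}^{-1}$. A graph with $i=1$ exists only if $j=2m$. Summing over $i$ completes the proof.
\end{proof}

\subsection{Removing the truncation}
The next lemma is Nelson's argument, as in \cite[Section 2.4]{OT}, with the dependence on $L$ made explicit.

\begin{lemma}\label{LEM:nelson}
There exist $c>0$ and an event $\cB$ such that
\[
\int_\cB|Y|\,(d\rho+d\nu)\le e^{-N^c}\|Y\|_{L^4(\mu)}
\]
for all $Y$, and such that the following holds outside $\cB$. We have $d\rho/d\nu=1+O(N^{-1/4})$, and the Fourier coefficients of $:\!|u|^{2m-2}u\!:-:\!|u_N|^{2m-2}u_N\!:$ with $|k|\le N^{1/2}$ are at most $N^{-1/4}$ in modulus.
\end{lemma}

\begin{proof}
By \eqref{conv}, we have $\|V-V_M\|_{L^2(\mu)}\les LM^{-1/2}$, and the Fourier coefficients in the statement are $O(N^{-1/2})$ in $L^2(\mu)$. The Wiener chaos estimate \cite[Theorem I.22]{Simon} states that $\|Y\|_{L^p(\mu)}\le(p-1)^{d/2}\|Y\|_{L^2(\mu)}$ for polynomials of degree $d$ and $p\ge2$. Since $L=N^{o(1)}$, it gives
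\[
\mu\big(|V-V_M|>M^{-1/4}\big)\le e^{-M^{c'}}\qquad\text{for }M\ge N,
\]
and a similar bound for each Fourier coefficient. Let $\cB$ be the union of the exceptional events for $V-V_N$ and for these coefficients.

We have $V_M\ge-CL^2(\log M)^m$. Decomposing according to the first $M\in2^{\mathbb N}N$ for which $|V-V_M|\le1$, we obtain $\int e^{-2\ld V}d\mu\le e^{CL^2\ell^{2m}}$. The same bound holds for $V_N$, and $Z,Z_N\ge1$ by Jensen's inequality. Hence the densities of $\rho$ and $\nu$ are bounded by $e^{CL^2\ell^{2m}}$ in $L^2(\mu)$. The first claim now follows from H\"older's inequality. It implies $Z_N/Z=1+O(N^{-1/4})$, and the remaining claims follow from the definition of $\cB$.
\end{proof}

\subsection{Wick polynomials for the Gibbs measure}
Let $\F$ be the space of polynomials in commuting variables $b_\kk$, $|k|\le N$. We write
\[
F=\sum_d\sum_{\kk_1,\dots,\kk_d}F_d(\kk_1,\dots,\kk_d)\,b_{\kk_1}\cdots b_{\kk_d}
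\]
with symmetric kernels $F_d$, whose arguments we call \emph{legs}. We give $\F$ the Fock norm $\|F\|^2=\sum_dd!\,\|F_d\|_{\ell^2}^2$, for which $\dd_\kk$ is the adjoint of $b_\kk$. All polynomials below have degree at most $\ell^{1/5}$.

A \emph{vertex} with $r\ge1$ incoming and $s\ge1$ outgoing legs is an operator
\[
L^{2-r-s}\sum v(\kk_1,\dots,\kk_r;\kk_1',\dots,\kk_s')\,b_{\kk_1'}\cdots b_{\kk_s'}\dd_{\kk_1}\cdots\dd_{\kk_r},
\]
where both groups of legs have the same total charge and the same total momentum $q$. We denote their total energies by $\Ein$ and $\Eout$. The kernel is block diagonal in $q$. Bounding each block by its Hilbert--Schmidt norm, we see that the norm of the vertex on polynomials of degree $d$ is at most
\begin{equation}\label{HS}
(d+s)^{\frac{r+s}2}\ \sup_q\Big(\Sm|v|^2\Big)^{\frac12}.
\end{equation}
Here the sum runs over the charges and over $r+s-2$ free momenta. On each side, we may choose which leg is determined by $q$.

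The Wick polynomial of $F$ with respect to $\nu$ is
\[
\W F=\big(e^{-K(\dd)}F\big)(a),\qquad\text{that is,}\qquad \W{e^{\xi\cdot b}}=e^{\xi\cdot a-K(\xi)} .
\]
Identities involving $\xi$ are understood as formal power series.

\begin{proposition}\label{PROP:gram}
We have $\big|\int\W F\cj{\W G}\,d\rho-\jb{F,G}\big|\lea\ld\|F\|\|G\|$.
\end{proposition}

\begin{proof}
We start from
\[
\int\W{e^{\xi\cdot b}}\W{e^{\xi'\cdot b}}d\nu=\exp\Big(\sum_\kk\xi_\kk\xi'_{\cj\kk}+K_1(\xi+\xi')-K_1(\xi)-K_1(\xi')\Big).
\]
It shows that $\int\W F\cj{\W G}d\nu$ is a sum over the partitions of the legs of $F$ and $G$ into blocks, each of which contains legs of both. The partitions using only Gaussian pairings give $\jb{F,G}$. Any other partition gives a tensor product of identity operators and of at least one vertex. By Lemma~\ref{LEM:cum}, such a vertex has $|v|\le\ld\ell^C\prod\jb{k_i}^{-1}$, so that $\Sm|v|^2\le\ld^2\ell^{C(r+s)}$. The number of partitions is $\lea1$. This proves the claim for $\nu$.

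Expanding $e^{-K(\dd)}$ gives the crude bound $\|\W F\|_{L^8(\mu)}\le e^{\ell^3}\|F\|$. We may thus pass from $\nu$ to $\rho$ by Lemma~\ref{LEM:nelson}.
\end{proof}

Let $H_N=\frac12\sum_\kk a_\kk a_{\cj\kk}+\ld V_N$. The Liouville operator of the truncated equation is
\[
\mathbb L=-i\sum_\kk e_\kk(\dd_{\cj\kk}H_N)\dd_\kk .
\]
Let $u$ be a Gibbs solution. Its Fourier coefficients are absolutely continuous in time. If all the legs of $F$ have frequency at most $N^{1/100}$, then, for almost every $t$,
\begin{equation}\label{chain}
\Big\|\frac d{dt}\W F(u(t))-(\mathbb L\W F)(u(t))\Big\|_{L^2}\le N^{-1/8}\|F\| .
\end{equation}
Here and below, $L^2$ norms of random variables refer to the probability space of $u$. Indeed, by the chain rule, the difference is a sum of $O(L^2N^{1/50})$ terms. Each is the product of $\pm i\ld\jb k\W{\dd_\kk F}$ and one of the Fourier coefficients in Lemma~\ref{LEM:nelson} or its conjugate. Since $u(t)$ has law $\rho$, that lemma and Proposition~\ref{PROP:gram} give \eqref{chain}.

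\section{On the Liouville operator}\label{SEC:3}

\subsection{Decomposition into vertices}
Let $E=\sum_\kk e_\kk b_\kk\dd_\kk$. It multiplies a monomial by its total energy. We also set $P_\kk=\dd_{\cj\kk}P$.

\begin{lemma}\label{LEM:alg}
We have $\mathbb L\W F=\W{(-iE+\ld A)F}$, where $A=A_1+\dots+A_{2m-1}+A_c$ is as follows.

\textup{(i)} $A_r$ is a vertex with $r$ incoming and $2m-r$ outgoing legs. Its kernel is $\Ein\prod\jb{k_i}^{-1}$ times a bounded function of the charges. The operators $A_+=A_1$ and $A_-=A_{2m-1}$ are given by
\begin{equation}\label{Apm}
A_+=-i\sum_\kk e_\kk P_\kk(b)\,\dd_\kk,\qquad A_-=-i\sum_\kk b_\kk\,(EP_\kk)(\dd).
\end{equation}

\textup{(ii)} $A_c$ is a sum of $\lea1$ vertices with $s\le2m-2$. In each of them, between $1$ and $2m$ of the incoming legs are called \emph{direct}, and
\begin{equation}\label{Ac}
|v|\le\ld\ell^C\,|\Edir|\,n(p)\prod\jb{k_i}^{-1}.
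\end{equation}
Here $\Edir$ is the total energy of the direct legs, and $p$ is the total momentum of the other incoming legs. If $r=s$, the factor $\ld$ can be replaced by $\ld^2$.
\end{lemma}

\begin{proof}
Let $\E^\xi$ be the expectation for the measure $e^{\xi\cdot a-K(\xi)}d\nu$. For any polynomial $Y$, we have
\[
Y(a)\W{e^{\xi\cdot b}}=\W{\E^\xi[Y(a+b)]\,e^{\xi\cdot b}},\qquad \E^\xi[Y(a+b)]=\big(e^{K(\xi+\dd)-K(\xi)}Y\big)(b),
\]
as one checks on exponentials. Hence $\mathbb L$ corresponds to the operator with symbol
\[
-i\sum_\kk e_\kk\xi_\kk\,\E^\xi[(\dd_{\cj\kk}H_N)(a+b)],
\]
where $\xi_\kk$ stands for $\dd_\kk$ acting first. Integration by parts gives $\E^\xi[\dd_{\cj\kk}H_N(a)]=\xi_{\cj\kk}$. Since $e_{\cj\kk}=-e_\kk$, the symbol vanishes at $b=0$. Let $\tilde\xi_\kk=\xi_{\cj\kk}$. The Gaussian part of $K$ cancels the Wick ordering in $V_N$ and translates $b$ by $\tilde\xi$. We conclude that the symbol of $A$ consists of the terms of positive degree in $b$ in
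\[
-i\,e^{K_1(\xi+\dd_b)-K_1(\xi)}\Big[\sum_\kk e_\kk\xi_\kk\frac{\dd}{\dd\xi_\kk}P(b+\tilde\xi)\Big].
\]
The sum in brackets multiplies each monomial of $P(b+\tilde\xi)$ by the total energy of its $\xi$ factors. These factors are the direct legs. Replacing the exponential by $1$ gives (i).

In any other term, some legs of $P$ are contracted with derivatives of $K_1$. Consider such a derivative, contracted with $j\ge1$ legs of $P$ and carrying $j'\ge0$ incoming legs of total momentum $p'$. By Lemma~\ref{LEM:cum} and \eqref{conv}, summing over the $j$ contracted legs gives at most $\ld\ell^CL^{j-j'}n(p')$ times the weights $\jb{k_i}^{-1}$ of the $j'$ legs. There are at most $2m$ such factors, and $\prod n(p')\les n(\sum p')$. This proves \eqref{Ac}. If $r=s$, then $j+j'\le(2m-s-1)+(r-1)<2m$, and Lemma~\ref{LEM:cum} gives the factor $\ld^2$.
\end{proof}

For a vertex $B$, we write $B(t)=e^{itE}Be^{-itE}$. This multiplies the kernel by $e^{it(\Eout-\Ein)}$. For an interval $I$ of length $h$, we have
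\[
\Big|\int_Ie^{ity}dt\Big|\le2\theta_h(y),\qquad\text{where}\quad\theta_h(y)=\min(h,|y|^{-1}).
\]

\subsection{Counting estimates}

\begin{lemma}\label{LEM:count}
Let $0<h\le L$ and $y\in\R$. Consider $s$ legs with fixed total momentum $q$, and denote their total energy by $\mathcal E$.

\textup{(i)} Let $s=2$. Set $D=\max(1,|q|)$ if the charges are equal. If they are opposite, assume $q\ne0$ and set $D=|q|$. Then, for dyadic $M\ge1$,
\[
\Sm_{\jb{k_2}\sim M}n(k_2)\,\theta_h(y-\mathcal E)^2\les\frac hM\Big(\frac1D+\frac hL\Big).
\]

\textup{(ii)} Let $3\le s\le2m-1$. Then, for $R\ge1$,
\[
\Sm_{\jb{k_1}\ge R}\ \prod_{i\ge2}n(k_i)\,\theta_h(y-\mathcal E)^2\les\sigma_N^{s-2}\,h\Big(\frac1R+\frac hL\Big).
\]
\end{lemma}

\begin{proof}
(i) Consider the set $\{|k_2|\les M:|y-\mathcal E|\le\epsilon\}$. For opposite charges, $\mathcal E$ is an affine function of $k_2$ with gradient of size $2|q|$. For equal charges, the set lies in an annulus of area $O(\epsilon)$, and the gradient has size $\sim|q|$ if $|q|\gg M$. In both cases, the set has area $O(M\epsilon/D)$ and is the difference of two convex sets of perimeter $O(M)$. Hence it contains $O(L^2M(\epsilon/D+1/L))$ lattice points. We multiply by $\epsilon^{-2}M^{-2}L^{-2}$ and sum over $\epsilon\in2^{\mathbb N}/h$.

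(ii) Fix $k_3,\dots,k_s$, and let $q'$ be the total momentum of the first two legs. If $q'\ne0$, we apply (i). Since $\jb{k_1}\ge R$, either $M\gtrsim R$ or $|q'|\gtrsim R$. The sum over $k_2$ is thus $\les h\big(R^{-1}(1+|q'|^{-1})+h/L\big)$. We conclude by using $\Sm_{q'\ne0}n(k_3)|q'|^{-1}\les1$. The condition $q'=0$ determines $k_3$, and so these terms contribute $O(L^{-2}\sigma_N^{s-2}h^2)$.
\end{proof}

\subsection{Time averages}

\begin{proposition}\label{PROP:avg}
For every interval $I$ of length $h\le T$, we have
\[
\Big\|\int_IA_r(t)dt\Big\|\le\ell^Ch^{1/2},\qquad\Big\|\int_IA_c(t)dt\Big\|\le\ld^{1/3}h^{1/2}.
\]
\end{proposition}

\begin{proof}
We use \eqref{HS} and write $\theta=\theta_h(\Eout-\Ein)$.

\smallskip\noindent
$\bullet$ {\bf The vertices $A_r$.} Let $M_{\rm in}$ and $M_{\rm out}$ be the largest values of $\jb k$ on the two sides. We let $q$ determine the legs where they are attained.

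If $|\Eout|<\frac12|\Ein|$, then $\Ein^2\theta^2\les\min(h^2\Ein^2,1)\les hM_{\rm in}^2$. The factor $M_{\rm in}^2$ cancels the weight of a determined leg, and the sum is at most $\ell^Ch$.

Otherwise, $\Ein^2\les|\Ein||\Eout|\les M_{\rm in}^2M_{\rm out}^2$, which cancels the weights of both determined legs. If one side has at least three legs, we apply Lemma~\ref{LEM:count}\,(ii) with $R=1$ on that side. There remains the case $r=s=2$, where we apply Lemma~\ref{LEM:count}\,(i). For opposite charges, we have the better bound $|\Ein|\les\min(1,|q|)M_{\rm in}^2$. This compensates for $D^{-1}$ and removes $q=0$.

\smallskip\noindent
$\bullet$ {\bf The vertices in $A_c$.} Let $M$ be the largest value of $\jb k$ among the direct legs, and let $R$ be the largest value among all the other legs. Then $|\Edir+\Eout-\Ein|\le(r+s)R^2$. If $|\Edir|\ge2(r+s)R^2$, we get $\Edir^2\theta^2\les hM^2$ as before. Otherwise, $\Edir^2\les(r+s)M^2R^2$. Hence
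\[
|v|^2\theta^2\lea\ld^2M^2\big(h+R^2\theta^2\big)n(p)^2\prod n(k_i).
\]
We let $q$ determine the largest direct leg and the largest outgoing leg. If $R$ is attained at an incoming leg, we replace the momentum of that leg by the variable $p$. In either case, every free momentum $z_i$ keeps a weight $n(z_i)$, and
\begin{equation}\label{cum2}
\Sm|v|^2\theta^2\lea\ld^2h+\ld^2\Sm\theta^2\prod n(z_i).
\end{equation}

Since $r+s$ is even, either $r=s\le2$ or $\max(r,s)\ge3$. In the first case there is an extra factor $\ld^2$, and $\theta\le h$ gives the bound $\ld^2h$. In the second case, $\Eout-\Ein$ is a quadratic polynomial in the coordinates of the $z_i$, whose quadratic part has integer coefficients. This quadratic part is not zero, because a nondegenerate quadratic form in at least three variables does not vanish on a hyperplane. We claim that
\begin{equation}\label{sublevel}
\Sm_{|\Eout-\Ein|\le\epsilon}\ \prod n(z_i)\lea\epsilon^{1/2}+L^{-1}.
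\end{equation}
If the square of a coordinate $x$ appears, then, with the other coordinates fixed, $x$ lies in two intervals of length $O(\epsilon^{1/2})$. This suffices, since $\sup_xn(x,x')$ is integrable in $x'$. Otherwise, the polynomial is affine in a coordinate $x$ with a slope which depends on another coordinate $x'$ through a nonzero integer coefficient. Then either $x'$ or $x$ lies in an interval of length $O(\epsilon^{1/2})$, according to whether the slope is smaller or larger than $\epsilon^{1/2}$. This proves \eqref{sublevel}.

With $\epsilon=h^{-4/5}$, we find that \eqref{cum2} is $\lea\ld^2(h+h^{8/5})\lea\ld^{4/5}h$.
\end{proof}

We also need a version in which the input depends on time. Let $2\le s\le2m-1$, and fix the charges of $s$ outgoing legs. For a function $g$ of their total momentum $q$, with values in a Hilbert space, set
\[
\cC g(\kk_1,\dots,\kk_s)=L^{1-s}v(\kk_1,\dots,\kk_s)g(q),\qquad\text{where}\quad|v|\les\max_i\jb{k_i}\prod_i\jb{k_i}^{-1}.
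\]

\begin{lemma}\label{LEM:smooth}
For $|I|\le T$, we have
\[
\Big\|\int_Ie^{it\Eout}\cC g(t)dt\Big\|\le\ell^C\gamma\,\|g\|_{L^2(I;\ell^2)}
\]
in the following cases:
\begin{itemize}
\item[(i)] $s\ge3$, or $s=2$ with equal charges, and $\gamma=1$;
\item[(ii)] $s\ge3$, $v$ is supported in $\{\max|k_i|\gtrsim\Ld\}$, and $\gamma=(\Ld^{-1}+T/L)^{1/2}$;
\item[(iii)] $s=2$, $g$ is supported in $\{|q|\ge\eta\}$ with $\eta\le1$, and $\gamma=\eta^{-1/2}$.
\end{itemize}
\end{lemma}

\begin{proof}
Different values of $q$ give orthogonal outputs. For fixed $q$, the square of the norm is $\Sm|v|^2\|\hat g(\Eout)\|^2$, where $\hat g(y)=\int_Ie^{ity}g(t)dt$. Inserting a smooth cutoff adapted to an interval of length $T$ and using the Cauchy--Schwarz inequality, we get
\[
\|\hat g(y)\|^2\les T^{-1}\int\theta_T(y-y')^2\|\hat g(y')\|^2dy'.
\]
The claim follows from Lemma~\ref{LEM:count} with $h=T$ and Plancherel's identity.
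\end{proof}

Cases (i) and (ii) apply to $A_+$, because its incoming frequency is at most a constant times its largest outgoing frequency.

\section{An a priori bound for Gibbs solutions}\label{SEC:4}

For $1\le j\le4J+1$, let $\F_j\subset\F$ consist of the polynomials of degree at most $2mj$ whose legs have frequency at most $N_j=\ld^{-10j}$. Let $\Pi_j$ be the orthogonal projection onto $\F_j$. On $\F_j$, we have
\begin{equation}\label{plain}
\|A\|\lea N_j,\qquad\|(1-\Pi_{j+1})A\|\lea N_j/N_{j+1}=\ld^{10}.
\end{equation}
Indeed, $|\Ein|$ and $|\Edir|$ are $\les N_j\jb k$, where $k$ is the largest (direct) incoming leg. We let $q$ determine that leg in \eqref{HS}, and we apply \eqref{conv} on the outgoing side.

Fix a Gibbs solution $u$ and a time $t_*\in[0,T]$. For $0\le t\le t_*$, define the random variable
\[
X_t(F)=\W{e^{-itE}F}\big(u(t_*-t)\big).
\]
By Proposition~\ref{PROP:gram}, $\|X_t(F)\|_{L^2}\le2\|F\|$. Let $\psi\in C^1([t_1,t_2];\F_j)$. From \eqref{chain}, Lemma~\ref{LEM:alg} and \eqref{plain}, we obtain
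\begin{equation}\label{duh}
X_{t_1}(\psi(t_1))-X_{t_2}(\psi(t_2))=\int_{t_1}^{t_2}X_t\Big(\Pi_{j+1}\big(\ld A(t)\psi-\dd_t\psi\big)\Big)dt+O\big(\ld^9(t_2-t_1)\sup\|\psi\|\big),
\end{equation}
where the error is measured in $L^2$. We will estimate such integrals by the following endpoint form of Young's inequality.

\begin{lemma}\label{LEM:sew}
Let $Y$ and $R$ be functions on an interval $I$, $|I|\le T$, with values in two Banach spaces. Let $Y\cdot R$ be a bilinear map of norm at most $1$ into a third one. Assume that
\[
\|Y(t)\|\le y,\quad\|Y(t)-Y(t')\|\le y'|t-t'|^{1/2},\quad\|R(t)\|\le\eta e^{\ell^2},\quad\Big\|\int_{I'}R\,dt\Big\|\le\eta|I'|^{1/2}
\]
for all $t,t'\in I$ and all intervals $I'\subset I$. Then
$\big\|\int_IY\cdot R\,dt\big\|\les\eta\big(y|I|^{1/2}+\ell^2y'|I|\big)$.
\end{lemma}

\begin{proof}
Divide $I$ into $2^i$ equal intervals. Let $\mathcal I_i$ be the integral obtained by freezing $Y$ at the left endpoint of each of them. Then $\|\mathcal I_0\|\le\eta y|I|^{1/2}$ and $\|\mathcal I_{i+1}-\mathcal I_i\|\le\eta y'|I|$. The true integral differs from $\mathcal I_i$ by at most $\eta y'|I|\,e^{\ell^2}(2^{-i}T)^{1/2}$. We take $i\sim\ell^2$.
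\end{proof}

\begin{proposition}\label{PROP:holder}
For $F\in\F_{3J}$ and $t,t'\in[0,t_*]$, we have
\[
\|X_t(F)-X_{t'}(F)\|_{L^2}\le\ell^C\ld|t-t'|^{1/2}\|F\| .
\]
\end{proposition}

\begin{proof}
Let $\mathsf K_j(\tau)$ be the smallest constant such that
\[
\|X_t(F)-X_{t'}(F)\|_{L^2}\le\mathsf K_j(\tau)\,\ld|t-t'|^{1/2}\|F\|
\]
for all $F\in\F_j$ and all $t,t'\in[0,t_*]$ with $\ld^2|t-t'|\le\tau$. By \eqref{duh} with $\psi\equiv F$ and \eqref{plain}, and by subdividing intervals, we have
\begin{equation}\label{K1}
\mathsf K_j(\tau)\lea N_j\ld^{-1}\tau^{1/2},\qquad\mathsf K_j(\tau)\le2(\tau/\tau')^{1/2}\mathsf K_j(\tau')\quad\text{for }\tau'\le\tau .
\end{equation}
Next, we apply Lemma~\ref{LEM:sew} to \eqref{duh}, with $Y(t)=X_t$ and $R(t)=\Pi_{j+1}A(t)F$. By Proposition~\ref{PROP:avg}, there is $B=\ell^C\ge2$ such that
\begin{equation}\label{K2}
\mathsf K_j(\tau)\le B\big(1+\tau^{1/2}\mathsf K_{j+1}(\tau)\big)\qquad\text{for }j\le4J .
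\end{equation}

Let $\tau\le B^{-10}$. Using \eqref{K2} three times and then \eqref{K1} with $\tau'=\tau^2$, we get
\[
\mathsf K_j(\tau)\le2B+B^3\tau^{3/2}\mathsf K_{j+3}(\tau)\le2B+2B^3\tau\,\mathsf K_{j+3}(\tau^2)\le2B+\tfrac12\mathsf K_{j+3}(\tau^2).
\]
Iterating gives $\mathsf K_{3J}(\tau)\le4B+\mathsf K_{3J+3i}(\tau^{2^i})$. We choose $i$ with $\ell^2\le2^i<2\ell^2$. Then $3i\le J$ and $\tau^{2^i}\le e^{-\ell^2}$, so the last term is at most $1$ by the first bound in \eqref{K1}. Thus $\mathsf K_{3J}(B^{-10})\le5B$. The second bound in \eqref{K1} now gives $\mathsf K_{3J}(\log\ell)\le\ell^C$.
\end{proof}

Combining the last two results, we obtain the tool that will be used on all error terms.

\begin{corollary}\label{COR:small}
Let $\eta\ge\ld$ and let $R:[0,t_*]\to\F_{3J}$ satisfy $\|R(t)\|\lea N_{3J}$. Assume that $\|\int_IR\,dt\|\le\eta\ld|I|^{1/2}$ for all intervals $I\subset[0,t_*]$. Then $\big\|\int_0^{t_*}X_t(R(t))dt\big\|_{L^2}\le\ell^C\eta$.
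\end{corollary}

\section{Construction of an approximate solution}\label{SEC:5}

\subsection{The ansatz}
Fix a radial function $\chi\in C_c^\infty(\{|k|<2\})$ with $0\le\chi\le1$ and $\chi=1$ on $\{|k|\le1\}$. We define $A_+^\Ld$, $S_k^\Ld$, $\Theta_\Ld$, $\Gamma_\Ld$ and $\cL_\Ld$ by inserting $\prod_{j=0}^{2m-1}\chi(k_j/\Ld)$ in the kernel of $A_+$ and in \eqref{lin}--\eqref{Gamma}. A function $f$ on $\R^2$ is called \emph{admissible} if it is supported in $\{|k|\le4\Ld\}$ and $\|f\|_{C^{10m}}\le\Ld^C$. The following lemma is proved in Appendix~\ref{SEC:A}.

\begin{lemma}\label{LEM:coef}
\textup{(i)} The function $\Theta_\Ld$ is admissible, $|\Theta_\Ld|\le\ell^C$, and $0\le\Gamma_\Ld\le\Gamma$. For $|k|\le\ell$, we have $|\Theta(k)-\Theta_\Ld(k)|\les\ell^2\Ld^{-1/2}$.

\textup{(ii)} We have $\cL\le\cL_\Ld\le0$ and $\|\cL-\cL_\Ld\|\les\Ld^{-1/2}$. For $0\le\tau\le\log\ell$, the function $\varphi_\tau=e^{\tau\cL_\Ld}\varphi$ and its derivative in $\tau$ are admissible.

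\textup{(iii)} Let $f_1,\dots,f_{2m-1}$ be admissible, $k\in\Z_L^2$ and $|\tau|\le T$. Then $\Sm e^{i\tau\Omega}\prod f_j(k_j)$ and $\int e^{i\tau\Omega}\prod f_j(k_j)\dk$ are at most $\Ld^C\jb\tau^{-2}$ in modulus, and they differ by at most $L^{-10}$.
\end{lemma}

On $\F$, we let $\Theta_\Ld$ and $\Gamma_\Ld$ act by multiplication by the sum of their values over all legs. Then $\D(t)=e^{-\ld^2t\Theta_\Ld}$ is a contraction for $t\ge0$. We write $\D_\beta(t)$ for the same operator acting only on a set $\beta$ of legs. Let
\[
Q_\varphi=L^{-1}\sum_k\varphi(k)\,b_{(1,k)}b_{(-1,k)} .
\]
We treat two cases in parallel:
\begin{itemize}
\item[(a)] $\psi^0(t)=\D(t)\,b_{\kk_1}\cdots b_{\kk_d}$, with $\boldsymbol\kk$ as in Theorem~\ref{THM:1};
\item[(b)] $\psi^0(t)=Q_{\varphi_{\ld^2t}}$, with $\varphi$ as in Theorem~\ref{THM:2}. In this case, we set $d_0=2$.
\end{itemize}
For $1\le j\le J$ and $0\le t\le T$, we define
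\begin{equation}\label{psi}
\psi^j(t)=\ld\int_0^t\D(t-t')A_+^\Ld(t')\psi^{j-1}(t')\,dt',\qquad\psi=\sum_{j=0}^J\psi^j\in\F_{2J}.
\end{equation}
All the legs have frequency at most $2\Ld$. With $\psi^{-1}=0$, we have
\begin{equation}\label{psi2}
\dd_t\psi^j=\ld^2\mathcal G_j\psi^j+\ld A_+^\Ld(t)\psi^{j-1}.
\end{equation}
Here $\mathcal G_j=-\Theta_\Ld$, except that $\mathcal G_0Q_f=Q_{\cL_\Ld f}$ in case (b).

The total variation of $\D$ on $[0,T]$ is at most $\ell^C$. Hence Lemma~\ref{LEM:smooth} and an integration by parts in $t'$ give
\begin{equation}\label{damped}
\Big\|\int_I\D(t-t')A_+^\Ld(t')g(t')dt'\Big\|\le\ell^C\|g\|_{L^2(I;\F)}\qquad\text{for }I\subset[0,t].
\end{equation}
The same bound holds if $g$ depends on additional variables in $L^2$. By induction on $j$,
\begin{equation}\label{size}
\|\psi^j(t)\|\le\ell^{C(j+1)},\qquad\|\psi^j(t)-\psi^j(t')\|\le\ell^{C(j+1)}\ld|t-t'|^{1/2}.
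\end{equation}
For $j=0$ in case (b), we used Lemma~\ref{LEM:coef}\,(ii) and compared sums with integrals.

\subsection{Dispersion keeps the legs apart}
We now pass to physical space. For fixed charges, the map
\[
F_d\longmapsto F(x_1,\dots,x_d)=L^{-d}\sum F_d(\kk_1,\dots,\kk_d)\,e^{i\sum\iota_jk_j\cdot x_j}
\]
is unitary from $\ell^2$ to $L^2$. Let $U(t)=e^{-ite_\kk}$ be the free propagator of one leg. For admissible $f$, let $G_\tau$ be the convolution kernel of $fU(\tau)$; the function $f$ may change from one occurrence to the next. For $|\tau|\le T$, we have
\begin{equation}\label{disp}
\|G_\tau\|_{L^\infty}\le\Ld^C\jb\tau^{-1},\qquad\|G_\tau\|_{L^2}\le\Ld^C,\qquad\|G_0\|_{L^1}\le\Ld^C .
\end{equation}
On $\R^2$ these are the usual bounds, and the kernel is at most $\Ld^C|x|^{-10m}$ for $|x|\gg\Ld\jb\tau$. Since $\Ld T\ll L$, they pass to the torus by periodization. On our frequencies, the weights $\jb k^{\pm1}$ and the damping factors $e^{-\ld^2\tau\Theta_\Ld(\kk)}$, $0\le\tau\le T$, agree with admissible functions.

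The operator $A_+^\Ld(t')$ replaces one leg, the \emph{parent}, by $2m-1$ \emph{children}, and then symmetrizes. We call the other legs \emph{old}. We estimate each position of the children separately. The number of positions, and the ratio between the Fock and $\ell^2$ norms, are at most $\Ld$.

In physical space, the parent is propagated to time $t'$ and evaluated at a point $y$. A child which is propagated to time $t_i$ and evaluated at $x_i$ contributes a factor $G_{t_i-t'}(x_i-y)$. Finally, one integrates in $y$. Suppose that we evaluate some of the children, but not all of them. The remaining children and the integration in $y$ define an operator of norm at most $\Ld^C$ on $L^2_y$. It then suffices to bound, in $L^2$ of $y$ and all the other variables, the function
\begin{equation}\label{Xi}
\prod_iG_{t_i-t'}(x_i-y)\cdot\big(fU(t')F\big)(y,\dots),
\end{equation}
where the product runs over the evaluated children and $fU(t')$ acts on the parent.

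The following seminorm measures how close two legs can get:
\[
\pp(F)=\sup_{t_1,t_2\in[0,T]}\ \sup_{w\in\T_L^2}\big\|\big(U(t_1)\otimes U(t_2)F\big)(x+w,x,\dots)\big\|_{L^2}.
\]
The norm is taken in $x$ and all the other variables, and $\pp(F)=0$ in degree less than two. Because of the supremum in $w$ and the last bound in \eqref{disp}, admissible multipliers on the two legs increase $\pp$ by a factor at most $\Ld^C$.

\begin{lemma}\label{LEM:prox}
We have $\pp(\psi^j(t))\lea\ld$ for $j\ge1$. Moreover, $\pp(\psi^0(t))\les L^{-1}$ in case \textup{(a)}, and $\pp(\psi^0(t))\le\Ld^C$ in case \textup{(b)}.
\end{lemma}

\begin{proof}
The bounds on $\psi^0$ follow by direct computation. For $j\ge1$, we consider the position of the two legs in \eqref{psi}.

Suppose that at least one of them, say the first, is a child. In \eqref{Xi}, we bound its factor $G$ in $L^\infty$. If the second leg is also a child, we bound the second factor in $L^2_x$. By \eqref{size} and \eqref{disp}, the contribution is
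\[
\lea\ld\int_0^t\jb{t_1-t'}^{-1}dt'\lea\ld .
\]

If both legs are old, the restriction to $x_1=x_2+w$ commutes with the vertex. By \eqref{damped}, the contribution is at most
\[
\Ld^C\ld T^{1/2}\sup_{t'}\pp(\psi^{j-1}(t'))\le\Ld^{C}\sup_{t'}\pp(\psi^{j-1}(t')).
\]
This position requires $\psi^{j-1}$ to have at least three legs, so it does not occur for $j=1$ in case (b). Each step of the induction costs a factor $\Ld^C$, and $\Ld^{CJ}\lea1$.
\end{proof}

Let $\beta$ be a set of $r$ legs, $2\le r\le2m-1$. We denote by $B_\beta(t)$ any operator which applies $U(t)$ and a fixed admissible multiplier to each leg in $\beta$, and then evaluates all these legs at a common point $x$. By Bernstein's inequality,
\begin{equation}\label{Bp}
\|B_\beta(t)F\|\le\Ld^C\pp(F).
\end{equation}
On our frequencies, $A_r(t)$ is a sum of operators $B_\beta(t)$, each followed by the creation of the outgoing legs at $x$.

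For a given $\beta$, we say that a position of the children in \eqref{psi} is \emph{leading} if
\begin{itemize}
\item[(L1)] all the legs in $\beta$ are children, or
\item[(L2)] we are in case (b), $j=1$, and $\beta$ consists of the old leg and $r-1$ children.
\end{itemize}

\begin{lemma}\label{LEM:lead}
Let $r\in\{2m-2,2m-1\}$ with $r\ge3$, let $j\ge1$, and let $0\le t_1\le t\le T$. Insert \eqref{psi} into
\[
B_\beta(t)\D_\beta(t-t_1)\psi^j(t_1).
\]
The leading positions contribute $\ld\int_0^{t_1}O(t')dt'$ with $\|O(t')\|\lea\jb{t-t'}^{-2}$. The other positions contribute a term of norm $\lea\ld^2$.
\end{lemma}

\begin{proof}
Let $\tau=t-t'$. We start with the leading positions.

If $r=2m-2\ge4$, then at least three children are evaluated at $x$, and at least one child is not. By \eqref{disp}, a product of three or more kernels $G_\tau$ has $L^2$ norm $\lea\jb\tau^{-2}$. The claim follows from \eqref{Xi}, together with \eqref{size} for (L1) and $\pp(\psi^0)\le\Ld^C$ for (L2).

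Let $r=2m-1$. In (L1), the parent is multiplied by a function of its momentum $k$, given by a sum as in Lemma~\ref{LEM:coef}\,(iii). In (L2), the result is a kernel with two legs and zero total momentum. Its entries are $L^{-1}$ times sums of the same type, in which one of the $f_i$ contains $\varphi_{\ld^2t'}$. In both cases, Lemma~\ref{LEM:coef}\,(iii) gives the claim.

There are three other types of positions.

\smallskip\noindent
$\bullet$ {\bf Case 1:} $\beta$ contains a child and at least two old legs. We bound the kernels $G_\tau$ in \eqref{Xi} in $L^\infty$, and we apply \eqref{Bp} to the old legs. The integrand is $\lea\jb\tau^{-1}\pp(\psi^{j-1})\lea\ld\jb\tau^{-1}$.

\smallskip\noindent
$\bullet$ {\bf Case 2:} $\beta$ contains $r-1\ge2$ children and one old leg, and we are not in (L2). We use $x$ and $w=y-x$ as variables in \eqref{Xi}. The product of the kernels has $L^2_w$ norm $\lea\jb\tau^{-1}$. For fixed $w$, the last factor has norm $\lea\pp(\psi^{j-1})\lea\ld$.

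In both cases, the integration $\ld\int dt'$ gives $\lea\ld^2$.

\smallskip\noindent
$\bullet$ {\bf Case 3:} $\beta$ contains only old legs. Then $B_\beta(t)$ commutes with the vertex. By \eqref{damped}, the contribution is at most
\[
\Ld^C\ld\,\big\|B_\beta(t)\D_\beta(t-t')\psi^{j-1}(t')\big\|_{L^2_{t'}([0,t_1])}.
\]
If $j=1$, we must be in case (a), and the function inside the norm is $\lea L^{-1}\le\ld^2$. If $j\ge2$, it is $\lea\ld\jb{t-t'}^{-1}+\ld^2$ by induction on $j$. Its $L^2_{t'}$ norm is thus $\lea\ld$. As before, each step of the induction costs a factor $\Ld^C$.
\end{proof}

\subsection{The kinetic terms}

\begin{proposition}\label{PROP:kin}
For $0\le j<J$ and $0\le t\le T$, we have
\begin{equation}\label{kin1}
\big\|\ld A_-(t)\psi^{j+1}(t)-\ld^2\mathcal G_j\psi^j(t)\big\|\lea\ld^3+\ld^2\jb t^{-1}.
\end{equation}
For $1\le j<J$, we also have
\begin{equation}\label{kin2}
\big\|\ld A_+^\Ld(t)^*\psi^{j+1}(t)-\ld^2\widetilde\Theta\psi^j(t)\big\|\lea\ld^3+\ld^2\jb t^{-1},
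\end{equation}
where $\widetilde\Theta$ is a sum over the legs of a multiplier satisfying $\Re\widetilde\Theta\le\Gamma_\Ld$.
\end{proposition}

\begin{proof}
We apply Lemma~\ref{LEM:lead} with $r=2m-1$ and $t_1=t$. Up to an error $\lea\ld^3$, only the leading positions remain. Let $\tau=t-t'$. In their integrand, we make the following replacements.

First, we replace $\D(\tau)$ by $1$. On each leg, the difference is $\ld^2\tau$ times an admissible function, so the error in the integrand is $\lea\ld^2\tau\jb\tau^{-2}$. Second, we replace $\psi^j(t')$ by $\psi^j(t)$. By \eqref{size}, or by Lemma~\ref{LEM:coef}\,(ii) for $j=0$ in case (b), the error is $\lea\ld\tau^{1/2}\jb\tau^{-2}$. Third, we replace the lattice sums by integrals, using Lemma~\ref{LEM:coef}\,(iii). Finally, we extend the integration in $\tau$ from $[0,t]$ to $[0,\infty)$. After multiplication by $\ld^2$, the total error is $\lea\ld^3+\ld^2\jb t^{-1}$.

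It remains to compute the resulting operator. We omit the cutoffs, of which each of the $2m$ momenta carries exactly one. For $\kk=(1,k)$,
\[
P_\kk(b)=L^{2-2m}\jb k^{-1}\sum\ \prod_{i\ge1}\jb{k_i}^{-1}\,b_{(1,k_1)}b_{(-1,k_2)}\cdots b_{(1,k_{2m-1})},
\]
and its monomials have energy $\jb k^2-\Omega$. There are $c_m$ ways of contracting $P_\kk(\dd)$ with $P_\kk(b)$. Hence, by \eqref{Apm}, the positions (L1) multiply a leg $(1,k)$ by
\[
-c_m\int_0^\infty\!\!\int(\jb k^2-\Omega)\,e^{i\tau\Omega}\prod_{i\ge1}n(k_i)\dk\,d\tau=-c_m\int_0^\infty(\jb k^2+i\dd_\tau)S_k^\Ld(\tau)\,d\tau=-\Theta_\Ld(k).
\]
They multiply a leg $(-1,k)$ by the complex conjugate. This proves \eqref{kin1}, except for $j=0$ in case (b).

In that case, all positions are leading. By \eqref{Apm},
\[
A_+Q_f=-iL^{-1}\sum_\kk e_\kk f(k)\,b_{\cj\kk}\,\dd_{\cj\kk}P(b).
\]
This is $-iL^{-1}P(b)$ with each monomial multiplied by $\Phi(f)$, if we give odd indices to the legs of positive charge. The monomial then has energy $-\Omega$. The term of $A_-$ with outgoing leg $\kk$ contracts all the legs but one, and the remaining leg must be $\cj\kk$. We add the contributions of $\kk=(1,k)$ and $\kk=(-1,k)$. The coefficient of $L^{-1}b_{(1,k)}b_{(-1,k)}$ is
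\[
-c_m\,n(k)\int_0^\infty\!\!\int(\jb k^2-\Omega)\,\Phi(f)\,2\cos(\tau\Omega)\prod_{i\ge1}n(k_i)\dk\,d\tau=\cL_\Ld f(k),
\]
since $\int_0^\infty2\cos(\tau\Omega)d\tau=2\pi\delta(\Omega)$. This completes the proof of \eqref{kin1}.

The adjoint $A_+^*=i\sum e_\kk b_\kk P_\kk(\dd)$ has the same form as $A_-$, with $-\Eout$ in place of $\Ein$. The same argument therefore gives \eqref{kin2}, where $\widetilde\Theta(k)=c_m\jb k^2\int_0^\infty S_k(\tau)d\tau$ is computed with the cutoff $\chi^2$. Since $\chi^2\le\chi$, we have $\Re\widetilde\Theta\le\Gamma_\Ld$.
\end{proof}

Next, we show that the last generation is small. The argument is a comparison with a pure birth process whose rate is linear in the population. Let $C_0=4m\sup\Gamma$ and $c_0=\min(1,(20C_0)^{-1})$.

\begin{proposition}\label{PROP:tail}
For $t$ as in \eqref{times}, we have $\|\psi^J(t)\|\le\ell^Ce^{-\frac16\ell^{1/20}}$.
\end{proposition}

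\begin{proof}
Let $w_j=\|\psi^j\|^2$ and $\gamma_j=2\ld^2\jb{\Gamma_\Ld\psi^j,\psi^j}$. Since $\psi^j$ has at most $2m(j+d_0)$ legs, we have
\[
0\le\gamma_j\le C_0\ld^2(j+d_0)w_j .
\]
By \eqref{psi2} and \eqref{kin2}, for $2\le j\le J$,
\[
\dd_tw_j\le-\gamma_j+\gamma_{j-1}+\epsilon_j,\qquad\text{where}\quad\int_0^T|\epsilon_j|dt\lea\ld .
\]
The function $z(t)=(1-\frac12e^{-C_0\ld^2t})^{-1}\in(1,2]$ solves $\dd_tz=-C_0\ld^2z(z-1)$. Hence
\begin{align*}
\dd_t\sum_{j=2}^Jz^{j+d_0}w_j
&\le\sum_{j=2}^Jz^{j+d_0}(z-1)\big(\gamma_j-C_0\ld^2(j+d_0)w_j\big)+C\gamma_1+C2^J\sum_j|\epsilon_j|\\
&\le C\gamma_1+C2^J\sum_j|\epsilon_j| .
\end{align*}
By \eqref{size}, $\gamma_1\le\ld^2\ell^C$. Integrating in time gives
\[
w_J(t)\le\ell^Cz(t)^{-J}\le\ell^C\exp\big(-\tfrac12Je^{-C_0\ld^2t}\big).
\]
Finally, $e^{-C_0\ld^2t}\ge\ell^{-1/20}$ under \eqref{times}.
\end{proof}

\section{Proof of Theorem \ref{THM:1} and Theorem \ref{THM:2}}\label{SEC:6}

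\subsection{The error terms}
We first show that $\psi$ describes the true dynamics in $L^2$.

\begin{proposition}\label{PROP:main}
Let $u$ be a Gibbs solution and let $t_*$ satisfy \eqref{times}. In both cases \textup{(a)} and \textup{(b)},
\[
\Big\|\W{\psi(0)}(u(t_*))-\W{e^{-it_*E}\psi(t_*)}(u(0))\Big\|_{L^2}\le e^{-\ell^{1/25}} .
\]
\end{proposition}

\begin{proof}
By \eqref{duh}, it suffices to estimate $\int_0^{t_*}X_t(\Pi_{2J+1}R(t))dt$, where $R=\ld A(t)\psi-\dd_t\psi$. By \eqref{psi2}, omitting the argument $t$, we have
\begin{align*}
R={}&\ld A_c\psi+\ld(A_+-A_+^\Ld)\psi+(\ld A_+^\Ld-\ld^2\mathcal G_J)\psi^J\\
&+\Big[\ld A_-\psi^0+\sum_{j<J}(\ld A_-\psi^{j+1}-\ld^2\mathcal G_j\psi^j)\Big]+\ld\sum_{r=2}^{2m-2}A_r\psi\\
=:{}&R_1+R_2+R_3+R_4+R_5 .
\end{align*}
For each term, we either bound its $L^1_t\F$ norm or apply Corollary~\ref{COR:small}. The pointwise bound required there follows from \eqref{plain} and \eqref{size}.

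\smallskip\noindent
$\bullet$ {\bf The term $R_1$.} We apply Lemma~\ref{LEM:sew} with $Y=\psi$ and $R=A_c$. By Proposition~\ref{PROP:avg} and \eqref{size}, we get $\|\int_IA_c\psi\,dt\|\lea\ld^{1/3}|I|^{1/2}$. Thus Corollary~\ref{COR:small} applies with $\eta\lea\ld^{1/3}$.

\smallskip\noindent
$\bullet$ {\bf The term $R_2$.} The kernel of $A_+-A_+^\Ld$ vanishes unless some outgoing frequency is $\gtrsim\Ld$. By Lemma~\ref{LEM:smooth}\,(ii) and \eqref{size}, we may take
\[
\eta=\ell^{CJ}(\Ld^{-1}+T/L)^{1/2}\le\Ld^{-1/3}.
\]

\smallskip\noindent
$\bullet$ {\bf The term $R_3$.} By Lemma~\ref{LEM:smooth}\,(i) and $|\Theta_\Ld|\le\ell^C$, we may take $\eta=\ell^Ce^{-\frac16\ell^{1/20}}$, in view of Proposition~\ref{PROP:tail}.

\smallskip\noindent
$\bullet$ {\bf The term $R_4$.} We have $\|A_-\psi^0\|\lea L^{-1}$ in case (a), and $A_-\psi^0=0$ in case (b). Together with \eqref{kin1}, this gives $\|R_4\|_{L^1_t\F}\lea\ld$.

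\smallskip\noindent
$\bullet$ {\bf The term $R_5$.} In case (b), $A_r\psi^0=0$, because the two legs of $\psi^0$ have total energy zero. Every other term $A_r(t)\psi^j(t)$ is, for fixed charges, of the form $e^{it\Eout}\cC g(t)$, with $s=2m-r\ge2$ outgoing legs. Here $g(t)$ is a sum of terms $B_\beta(t)\psi^j(t)$, and $q$ is the variable dual to $x$. By Lemma~\ref{LEM:prox} and \eqref{Bp}, $\|g(t)\|\lea\ld$.

If $s\ge3$, or if $s=2$ and the outgoing charges are equal, Lemma~\ref{LEM:smooth}\,(i) gives $\eta\lea\ld$. If $s=2$ and the charges are opposite, Lemma~\ref{LEM:smooth}\,(iii) handles the part $|q|\ge\ld^{1/2}$ with $\eta\lea\ld^{3/4}$. For the remaining part, we claim that
\begin{equation}\label{lowq}
\big\|\mathbf 1_{|q|<\ld^{1/2}}\,g(t)\big\|\lea\ld^{5/4}.
\end{equation}
Since $\|\cC\|\le\ell^C$, this bounds its contribution to $\|R_5\|_{L^1_t\F}$ by $\lea\ld^{9/4}T\lea\ld^{1/4}$.

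If $m=2$, the two incoming legs also have opposite charges, so that $\Ein=\pm q\cdot(k_1+k_2)$. The factor $q$ gives \eqref{lowq}.

Let $m\ge3$, so that $r=2m-2\ge4$. For $j=0$ in case (a), we have $\|g\|\lea L^{-1}$. For $j\ge1$, we use Lemma~\ref{LEM:lead}. In position (L1), for a fixed momentum of the parent, the kernel of $O(t')$ has the single free momentum $q$, and its entries are $\lea L^{-1}$. In position (L2), $O(t')$ has two free momenta, one of which is $q$, and its entries are $\lea L^{-2}$. In both cases, restricting $q$ to a ball of radius $\ld^{1/2}$ gives a norm $\lea\ld^{1/2}$. Hence the left-hand side of \eqref{lowq} is
\[
\lea\ld^2+\ld\int_0^\infty\min(\ld^{1/2},\jb\tau^{-2})\,d\tau\les\ld^{5/4}.
\]

The largest of all these contributions is that of $R_3$, and the proposition follows.
\end{proof}

\subsection{Conclusion}
Let $F'\in\F$ have bounded norm and bounded degree. By Propositions~\ref{PROP:main} and~\ref{PROP:gram} and by \eqref{size}, for $t$ as in \eqref{times},
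\begin{equation}\label{final}
\E\Big[\W{\psi(0)}(u(t))\cj{\W{F'}(u(0))}\Big]=\sum_{j=0}^J\jb{e^{-itE}\psi^j(t),F'}+O\big(e^{-\ell^{1/25}}\big).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{THM:1}]
We take case (a), and we let $F'$ be the monomial associated with $\boldsymbol\kk'$. By Lemma~\ref{LEM:cum}, the polynomials $\W{\psi(0)}$ and $\W{F'}$ differ from $H_{\boldsymbol\kk}$ and $H_{\boldsymbol\kk'}$ by $O(\ld\ell^C)$ in $L^2(\rho)$. Since $F'$ is a single monomial, $\|(A_+^\Ld)^*F'\|\lea L^{-2}$. Hence, by \eqref{psi}, the terms with $j\ge1$ in \eqref{final} are $\lea\ld TL^{-2}\le\ld$. The term $j=0$ is
\[
\prod_je^{-ite_{\kk_j}-\ld^2t\Theta_\Ld(\kk_j)}\int H_{\boldsymbol\kk}\cj{H_{\boldsymbol\kk'}}\,d\mu .
\]
By Lemma~\ref{LEM:coef}\,(i), we may replace $\Theta_\Ld$ by $\Theta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{THM:2}]
We take case (b) and $F'=Q_{\varphi'}$. The polynomial $\W{Q_\varphi}$ differs from $\zeta_\varphi$ by the constant $\int\W{Q_\varphi}d\rho$, which is $\lea\ld$ by Proposition~\ref{PROP:gram}. The terms with $j\ge1$ in \eqref{final} vanish, since the degrees are different. The term $j=0$ is
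\[
\Sm\varphi_{\ld^2t}(k)\cj{\varphi'(k)}=\int\big(e^{\ld^2t\cL_\Ld}\varphi\big)\cj{\varphi'}\,\frac{dk}{(2\pi)^2}+O(\Ld^CL^{-1}).
\]
By Lemma~\ref{LEM:coef}\,(ii), $\|e^{\tau\cL}-e^{\tau\cL_\Ld}\|\les\tau\Ld^{-1/2}$. This completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{COR:erg}]
The polynomial $Q(|a_k|^2)-\int_0^\infty Q(y)e^{-y}dy$ is a linear combination of the Laguerre polynomials $:\!|a_k|^{2d}\!:$ with $d\ge1$. A time translate of a Gibbs solution is a Gibbs solution. By Theorem~\ref{THM:1}, the correlation of this polynomial between two times $t',t''\in[0,t]$ is therefore at most
\[
C_Q\big(e^{-2\Gamma(k)\ld^2|t'-t''|}+e^{-\ell^{1/30}}\big).
\]
We integrate in $t'$ and $t''$.
\end{proof}

\appendix

\section{The kinetic coefficients}\label{SEC:A}

In this appendix, we prove Proposition~\ref{PROP:coef} and Lemma~\ref{LEM:coef}.

\subsection{Oscillatory integrals}
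Write $k_j=k+y_j$. Then $\Omega=\sum_{j\ge1}(-1)^j|y_j|^2$ on the subspace $\sum_{j\ge1}(-1)^jy_j=0$. This quadratic form does not depend on $k$. It is nondegenerate, because $\sum_{j\ge1}(-1)^j\ne0$, and it has $4m-4\ge4$ variables. Hence the Fourier transform of $e^{i\tau\Omega}$ has constant modulus $C|\tau|^{2-2m}$.

Let the $f_j$ be compactly supported, and let $\|f_j\|_W$ be the $L^1$ norm of the Fourier transform of $f_j$. By Parseval's identity,
\begin{equation}\label{osc}
\Big|\int e^{i\tau\Omega}\prod_{j\ge1}f_j(k_j)\dk\Big|\les|\tau|^{-2}\prod_{j\ge1}\|f_j\|_W\qquad\text{for }|\tau|\ge1 .
\end{equation}
This gives the bound on the integral in Lemma~\ref{LEM:coef}\,(iii). By Poisson summation, the sum differs from the integral by the Fourier transform of the integrand at the nonzero points $x\in L\Z^{4m-4}$. At these points, the gradient of the phase is at least $|x|/2$, since $\Ld T\ll L$. Integrating by parts $10m$ times completes the proof of (iii).

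The function $n$ is the Fourier transform of a probability measure. Hence $\chi(\cdot/\Ld)$ and $n\chi(\cdot/\Ld)$ have $W$-norm $O(1)$. From \eqref{osc} and the integral form of \eqref{conv}, we get $|S_k^\Ld(\tau)|\les\jb\tau^{-2}$. Letting $\Ld\to\infty$ gives the same bound for $S_k$. For $|k|\le\ell$, it follows that
\[
|S_k(\tau)-S_k^\Ld(\tau)|\les\min(\Ld^{-1},\tau^{-2}),
\]
which gives the bound on $\Theta-\Theta_\Ld$.

Next, recall that $\Theta_\Ld(k)=c_m\int_0^\infty(\jb k^2+i\dd_\tau)S_k^\Ld\,d\tau$. The integral over $[0,1]$ is $\les\jb k^2S_k^\Ld(0)\le\ell^C$. For $\tau\ge1$, we write $\jb k^2-\Omega=-\sum_{j\ge1}(-1)^j\jb{k_j}^2$. Each $\jb{k_j}^2$ cancels a factor $n(k_j)$, and so the integrand is $O(\tau^{-2})$ by \eqref{osc}. Thus $|\Theta_\Ld|\le\ell^C$. In the variables $y_j$, derivatives in $k$ fall only on the amplitude. Hence \eqref{osc} also shows that $\Theta_\Ld$ is admissible.

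\subsection{The resonant manifold}
Consider the part of \eqref{Gamma} where $\max_{j\ge1}\jb{k_j}\sim M$. Since $\jb k\les M$, the factor $\jb k^2$ cancels the weight of the largest leg. The proof of Lemma~\ref{LEM:count}\,(ii) applies to integrals, without the term $h/L$ and with $\log(2M)$ in place of $\sigma_N$. Dividing by $h$ and letting $h\to\infty$, we see that this part is $\les M^{-1}\log^C(2M)$. Summing over dyadic $M$, we obtain
\[
\sup\Gamma<\infty,\qquad0\le\Gamma-\Gamma_\Ld\les\Ld^{-1/2}.
\]

The measure $\delta(\Omega)\prod_{j\ge0}n(k_j)\dk\,dk$ is invariant under the permutations which preserve or exchange the sets of even and odd indices. Symmetrizing, we get
\[
-\int\cL f\,\cj g\,dk=\frac{\pi c_m}m\int\delta(\Omega)\,\Phi(f)\cj{\Phi(g)}\prod_{j\ge0}n(k_j)\dk\,dk .
\]
By the Cauchy--Schwarz inequality in the sum defining $\Phi$, we have $0\le-\cL\le4m\Gamma$. In the same way, $\cL_\Ld\le0$ and $0\le\cL_\Ld-\cL\le4m(\Gamma-\Gamma_\Ld)$. This completes the proof of Proposition~\ref{PROP:coef} and gives the first part of Lemma~\ref{LEM:coef}\,(ii).

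Finally, the range of $\cL_\Ld$ consists of functions supported in $\{|k|\le2\Ld\}$. We use the variables $y_j$ once more. They show that the iterated commutators of $\cL_\Ld$ with $\nabla_k$ have the same form as $\cL_\Ld$, with differentiated amplitudes. By the Cauchy--Schwarz inequality and the bound on $\Gamma$, these commutators have norm at most $\Ld^C$ on $L^2$. Since $e^{\tau\cL_\Ld}$ is a contraction, Duhamel's formula and induction on $i$ give
\[
\|\varphi_\tau\|_{H^i}+\|\dd_\tau\varphi_\tau\|_{H^i}\le\Ld^{C_i}\qquad\text{for }0\le\tau\le\log\ell .
\]
Sobolev's inequality with $i=10m+2$ completes the proof of Lemma~\ref{LEM:coef}.

\end{document}
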